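\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,euscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\sR}{{}^*\bR}
\newcommand{\eB}{\EuScript B}
\newcommand{\eF}{\EuScript F}
\newcommand{\eH}{\EuScript H}
\newcommand{\eQ}{\EuScript Q}
\newcommand{\eU}{\EuScript U}
\newcommand{\SD}{\EuScript S_D}
\newcommand{\ve}{\varepsilon}
\newcommand{\vfi}{\varphi}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
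\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\begin{document}

\title{Analytic Morse--Bott flows are tame}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct one $o$-minimal structure in which the gradient flow of every real analytic Morse--Bott function, for every real analytic metric on a compact manifold, is definable. No genericity, nonresonance or transversality assumption is needed. More generally, the flow of an analytic vector field with normally hyperbolic zeros on a compact manifold is definable in an $o$-minimal structure if and only if its orbits have uniformly bounded lengths and its eigenvalues are real. The structure also defines the transition maps of all planar hyperbolic saddles, with parameters, and all of Ilyashenko's almost regular germs. This proves a conjecture of Galal, Kaiser and Speissegger.
\end{abstract}

\maketitle
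\tableofcontents

\section*{Introduction}

Informally, a flow is tame if nothing in it oscillates, however long one waits. Formally, its graph is required to be definable in an $o$-minimal structure. The stable and unstable varieties of such a flow can be triangulated and have finite volume, whether or not they meet transversally.

Nicolaescu, who introduced these flows, proved in \cite[\S 4]{N} that a real analytic Morse function has a tame gradient flow for a \emph{dense set} of real analytic metrics. His metrics are chosen so that the Poincar\'e--Siegel theorem linearizes the gradient at each critical point. Resonances and small divisors obstruct such a linearization in general. We show that they do not obstruct tameness.

\begin{thmA}
There is an $o$-minimal structure $\SD$, containing the restricted analytic functions and the exponential, with the following property. For every compact real analytic manifold $M$, every real analytic metric $g$ and every real analytic Morse--Bott function $f$ on $M$, the flow of $-\nabla^gf$ is $\SD$-definable.

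If $(f_b,g_b)$ is a real analytic family, and $f_b$ is Morse for all $b$ in a compact subanalytic set $B$, then the flow is $\SD$-definable jointly in time, position and $b\in B$.
\end{thmA}

Manifolds are taken to be analytically embedded in a Euclidean space. A zero $p$ of an analytic vector field $\xi$ is \emph{normally hyperbolic} if the zero set $Z$ is an analytic submanifold near $p$, and exactly $\dim_pZ$ eigenvalues of $D\xi(p)$ lie on the imaginary axis. For fields with such zeros we can say exactly when the flow is tame.

\begin{thmB}
Suppose $\xi$ is a real analytic vector field on a compact real analytic manifold, and all its zeros are normally hyperbolic. Denote its flow by $\Phi$. The following are equivalent.

\noindent(a) $\Phi$ is definable in some $o$-minimal structure.

\noindent(b) $\Phi$ is $\SD$-definable.

\noindent(c) The lengths $\int_\bR|\xi(\Phi_ty)|\,dt$ are bounded independently of $y$, and $D\xi$ has only real eigenvalues at every zero.
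\end{thmB}

The structure $\SD$ is generated by what we call Dulac functions. They depend on parameters and on a large time, and have asymptotic expansions, which may diverge, in exponentials whose exponents vary with the parameters. Most of the paper is devoted to the next statement.

\begin{thmC}
The structure $\SD$ generated by the Dulac functions is $o$-minimal.
\end{thmC}

The closest earlier result is due to Kaiser, Rolin and Speissegger \cite{KRS}. They proved that the transition maps of \emph{nonresonant planar} saddles are definable in an $o$-minimal structure, and asked whether transition maps in general are. Galal, Kaiser and Speissegger \cite{GKS} placed Ilyashenko's almost regular germs, which account for the resonant saddles, in a Hardy field, and conjectured that these germs generate an $o$-minimal structure. Theorem C proves this conjecture. It also answers the question of \cite{KRS} for all hyperbolic saddles, even in families with varying eigenvalues (Corollary \ref{cor: saddle}). Finiteness theorems for limit cycles in families are the subject of the preprints of Mourtada \cite{Mo} and OpenAI \cite{OAI}. We use no result from either.

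Several ingredients of the proof are borrowed. The Phragm\'en--Lindel\"of argument is Ilyashenko's \cite{Il}. Hardy fields with complex continuations come from \cite{GKS,KS}, and elimination by Weierstrass division from \cite{DD}. Our divided differences are a form of the \'Ecalle--Roussarie compensators. The plan of following an escaping sequence, ordering its large scales and testing identities on complex paths also appears in \cite{OAI}. The passage from finiteness to $o$-minimality is due to Lion \cite{Li} and Wilkie \cite{Wi}. Our own device is the notion of frame. It keeps the many-variable geometry real, and confines continuation to large complex domains to a supply of curves.

Two limitations should be stated. First, in \cite{N} the word ``tame'' refers to the pfaffian closure of the subanalytic sets. We do not claim that our flows are definable in that particular structure. The pfaffian closure of $\SD$, which is $o$-minimal by \cite{Sp}, accommodates both kinds of flows. Second, we do not treat critical points more degenerate than Morse--Bott ones. Tameness in that generality would imply the finiteness conjecture for gradient trajectories discussed in \cite{KMP}.

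The material is arranged as follows. Section \ref{s: 1} defines $\SD$ and reduces Theorem C to a finiteness theorem. Section \ref{s: 2} contains the complex analysis in one variable. Frames are introduced in Section \ref{s: 3}, enlarged in Section \ref{s: 4}, and used in Section \ref{s: 5} to prove the finiteness theorem. Section \ref{s: 6} expresses a flow near a zero through Dulac functions, and Section \ref{s: 7} proves Theorems A and B.

\section{Dulac functions}\label{s: 1}

A holomorphic function is called \emph{real} if it is real at real points. Fix an open polydisc $P\subset\bC^n$ with real center, and finitely many bounded real holomorphic functions $\lambda_j$ on $P$. Let $\Lambda$ be the real vector space spanned by $1$ and the $\lambda_j$.

The divided difference of $\zeta\mapsto e^{\zeta t}$ at the nodes $\mu_0,\dots,\mu_j$ is
\[
E[\mu_0,\dots,\mu_j](t)=t^je^{\mu_0t}\,\Theta_j\bigl((\mu_1-\mu_0)t,\dots,(\mu_j-\mu_0)t\bigr),
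\]
where $\Theta_j(w)$ is the integral of $e^{\theta\cdot w}$ over the simplex $\{\theta_i\ge0,\ \sum\theta_i\le1\}$. It is symmetric in the nodes, and
\begin{equation}\label{eq: rec}
(\mu_0-\mu_j)E[\mu_0,\dots,\mu_j]=E[\mu_0,\dots,\mu_{j-1}]-E[\mu_1,\dots,\mu_j].
\end{equation}
Each derivative $\pa^\beta\Theta_j(w)$ is bounded by $\exp\sum|\re w_i|$, and is a multiple of a divided difference of $\exp$ at the repeated nodes $0,w_1,\dots,w_j$. Hence \eqref{eq: rec} yields
\begin{equation}\label{eq: theta}
\text{a field of analytic germs containing $\bR$, $w_i$, $e^{w_i}$ contains all $\pa^\beta\Theta_j(w)$.}
\end{equation}

An \emph{exponential polynomial} is a finite sum of terms
\[
c(a)E[\mu_0(a),\dots,\mu_j(a)](t),
\]
with $\mu_i\in\Lambda$ and $c$ bounded, real and holomorphic on $P$. Equivalently, it is a solution of an equation $\prod_i(\pa_t-\mu_i)p=0$ with bounded real holomorphic Cauchy data. Such functions are the components of solutions of triangular linear systems with diagonal in $\Lambda$, so taking tensor products shows that they form an algebra. If such an operator kills $p$, its square kills $\pa_ap$. Thus the algebra is stable under differentiation, provided we shrink $P$.

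\begin{definition}
Let $\ve,T>0$, and let $D$ be the set of $(a,t)\in P\times\bC$ such that
\[
\re t>T,\quad|\im t|<\ve(\re t)^2,\quad|\im\lambda_j(a)\,\im t|<\ve\re t\ \ \forall j.
\]
A real holomorphic function $F$ on $D$ is a \emph{Dulac function} if for every $N$ there is an exponential polynomial $p_N$ such that $|F-p_N|\le C_Ne^{-N\re t}$ on $D$.

We denote by $\SD$ the structure generated over the semialgebraic sets by the restrictions of all Dulac functions to the \emph{real cylinders} $B\times[T',\infty)$, where $B\subset P\cap\bR^n$ is a compact box and $T'>T$.
\end{definition}

Bounded real holomorphic functions of $a$, and $e^{-t}$, are Dulac functions. So $\SD$ contains the restricted analytic functions and $\exp$. An almost regular germ has an expansion $\sum p_k(t)e^{-\nu_kt}$, with $p_k$ polynomials and $\nu_k\to\infty$, on a standard quadratic domain. It is therefore a Dulac function with no parameters.

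If we slightly decrease $P,\ve$ and increase $T$, then around each point $(a,t)$ of the new domain a polydisc of radius $c/\re t$ lies in $D$. By the Cauchy estimates, the derivatives of a Dulac function are Dulac functions.

We will need the following criterion. It combines Lion's theorem \cite{Li} with Wilkie's theorem of the complement \cite{Wi}.

\begin{theorem}[Lion, Wilkie]\label{th: LW}
For each $n$ let $\eF_n$ be an algebra of real analytic functions on $\bR^n$ containing the affine functions. Suppose the family is stable under partial derivatives, right composition with affine maps, and reciprocals of nowhere vanishing functions. Suppose that every fiber of every map $\bR^n\to\bR^n$ with components in $\eF_n$ contains only finitely many points where the Jacobian is nonzero. Then the $\eF_n$ generate an $o$-minimal structure.
\end{theorem}

\begin{theorem}[Finiteness]\label{th: fin}
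Let $F_i(a^i,t^i)$ be finitely many Dulac functions in disjoint sets of variables. Let $X$ be a subset of the product of some $\bR^k$ with one real cylinder for each $F_i$. If $X$ is defined by finitely many polynomial equations and inequalities in the coordinates and the $F_i$, then $X$ has finitely many connected components.
\end{theorem}

The proof occupies Sections \ref{s: 2}--\ref{s: 5}.

\begin{proof}[Proof of Theorem C]
Given a Dulac function and a real cylinder, substitute $c_j+r_ja_j(1+a_j^2)^{-1/2}$ for $a_j$, and $T'+t^2$ for $t$. This gives an everywhere defined analytic function, which encodes $F$ on the interior of the cylinder. Let $\eF$ be the smallest family of algebras containing these functions, the affine functions and $(1+t^2)^{-1/2}$, and stable under affine substitutions and the allowed reciprocals. It is stable under differentiation, and it generates $\SD$. Introducing a variable for each argument and each square root, we see that a fiber of a map with components in $\eF$ is a projection of a set $X$ as in Theorem \ref{th: fin}. So it has finitely many isolated points, and Theorem \ref{th: LW} applies.
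\end{proof}

\section{Hardy fields on standard domains}\label{s: 2}

A \emph{gauge} is a bounded, continuous, nonincreasing function $\eta$ on $(0,\infty)$ such that $\int_1^\infty\eta(r)\,dr/r<\infty$ and $\eta(r)\ge r^{-1/3}$ for large $r$. It determines the \emph{standard domain}
\[
\Omega_\eta=\bigl\{s\in\bC;\ \re s>|s|\,\eta(|s|)\bigr\}.
\]
A statement holds \emph{on} $\Omega_\eta$ if it holds at all its points of sufficiently large modulus, and $o$, $O$ refer to $|s|\to\infty$.

Sums and multiples $C\eta$, $C\ge1$, of gauges are gauges, and so are $\eta(\sqrt r/C)$ and $\frac1r\int_0^r\eta$. For every gauge $\eta$ there is a gauge $\tilde\eta$ with $\tilde\eta/\eta\to\infty$: take $\eta+\sum_j\min(\eta,c_j)$ with $c_j\to0$ fast enough. The unit discs centered in the domain of $3\eta(r/2)$ lie in $\Omega_\eta$, so Cauchy estimates are available on a smaller standard domain.

\begin{lemma}\label{lemma: PL}
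If $f$ is holomorphic on a standard domain, and is $O(e^{-N\re s})$ there for every $N$, then $f=0$.
\end{lemma}

\begin{proof}
For $\re w\ge0$ set $\psi(w)=\int_0^\infty\eta(r)\frac{w}{w+r}\,dr$. Since $|w/(w+r)|\le\min(1,|w|/r)$, we have $\psi(w)=o(|w|)$. Since $\re\frac{w}{w+r}\ge|w|^2/(|w|+r)^2$, we have $\re\psi(w)\ge\frac29|w|\eta(|w|/2)$. Hence, for large $R$, the map $\chi(w)=R+w+10\psi(w)$ sends the closed right half-plane into the part of $\Omega_\eta$ where $f$ is holomorphic, and $\re\chi(w)\ge\re w$. Each function $e^{Nw}f(\chi(w))$ is bounded. By the Phragm\'en--Lindel\"of principle it is bounded by $\sup|f\circ\chi|$. Let $N\to\infty$.
\end{proof}

By a \emph{Hardy field} we mean a field of germs at $+\infty$ of real analytic functions of $s$, containing $\bR(s)$ and stable under $d/ds$. Its elements are eventually monotone.

\begin{definition}
(a) A Hardy field is \emph{standard} if it is real closed, each element extends holomorphically to a standard domain, and each bounded element is bounded on a standard domain.

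\noindent(b) A Hardy field is \emph{slow} if $f'/f\to0$ for all $f\ne0$. A holomorphic function on a standard domain is \emph{slow} there if it is $O(e^{\delta\re s})$ for every $\delta>0$.
\end{definition}

The convergent Puiseux series in $1/s$ form a slow standard field.

\begin{lemma}\label{lemma: est}
Let $\eH$ be a standard Hardy field.

\noindent(a) If $h\in\eH$ is bounded, there is a gauge $\eta$ such that $|sh'(s)|\le\eta(|s|)$ and $|h(s)-h(|s|)|\le\eta(|s|)$ on $\Omega_\eta$.

\noindent(b) If $\eH$ is slow, each of its elements is slow on some standard domain.
\end{lemma}

\begin{proof}
(a) Set $g=sh'$. Since $h$ is monotone and bounded, $\int^\infty|g(r)|\,dr/r<\infty$, and $|g|$ eventually decreases. If $sg$ is bounded, it is bounded on a standard domain and the first estimate follows. Otherwise $s|g|$ increases, so $-1\le sg'/g\le0$ on the real axis. Then $sg'/g$ is bounded on a standard domain, and integration along circular arcs gives $|g(s)|\le C|g(|s|)|$. This proves the first estimate. The second follows by integrating along the same arcs and enlarging $\eta$.

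(b) Let $f>0$ and $h=f'/f\to0$. Take $\eta$ as in (a). Integrating along the real axis and then along an arc, we obtain
\[
\log f(s)=sh(s)-\int^s\zeta h'(\zeta)\,d\zeta+\mathrm{const}.
\]
Hence $\log|f(s)|=o(\re s)+O(|s|\eta_1(|s|))$, where $\eta_1(r)=\frac1r\int_0^r\eta$. This is $o(\re s)$ on $\Omega_{\tilde\eta}$ if $\tilde\eta/\eta_1\to\infty$.
\end{proof}

Suppose $\eH$ is slow and standard. We denote by $\eH^e$ the set of real germs $g$ with the following property. There are a standard domain $\Omega$ and a series $\sum g_\alpha e^{-\alpha s}$, $g_\alpha\in\eH$, with finitely many terms in each range $\alpha\le N$, such that $g$ is holomorphic on $\Omega$, all the $g_\alpha$ are slow on $\Omega$, and
\[
g-\sum_{\alpha\le N}g_\alpha e^{-\alpha s}=O(e^{-N\re s})\ \text{ on }\Omega,\quad\forall N.
\]

\begin{proposition}\label{prop: He}
$\eH^e$ is a standard Hardy field containing $\eH$, and $g'/g$ is bounded for every nonzero $g\in\eH^e$.
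\end{proposition}

\begin{proof}
It is a ring, and it is stable under $d/ds$ by the Cauchy estimates. If $g\ne0$, its series is nonzero by Lemma \ref{lemma: PL}. Let $g_\alpha$ be the first nonzero coefficient. On a smaller domain $1/g_\alpha$ is slow, so
\[
g=g_\alpha e^{-\alpha s}\bigl(1+O(e^{-\delta\re s})\bigr),\quad\delta>0.
\]
The geometric series shows that $1/g\in\eH^e$. The same formula shows that a bounded $g$ is bounded on a standard domain, and termwise differentiation shows that $g'/g$ is bounded.

The map $g\mapsto\alpha$ is a valuation, with value group $\bR$ and residue field $\eH$. Consider an equation $c_0+c_1w+\dots+c_dw^d=0$ over the valuation ring, with $c_1$ a unit and $c_0$ a nonunit. The iteration $w\mapsto-(c_0+c_2w^2+\cdots)/c_1$, started at $0$, converges uniformly on a fixed standard domain. Its $j$-th term is within $O(e^{-j\delta\re s})$ of the limit, and all its terms have coefficients that are slow on that domain. So the limit is in $\eH^e$, and the valuation is henselian. A henselian field with divisible value group and real closed residue field is real closed.
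\end{proof}

\begin{lemma}[Change of parameter]\label{lemma: par}
Suppose $\eH$ is standard and $f'/f$ is bounded for all nonzero $f\in\eH$. Let $\sigma\in\eH$ satisfy $\sigma/s\to+\infty$. Then the inverse function $s(\sigma)$ extends holomorphically to a standard domain and, given any standard domain $\Omega$, maps a smaller one into $\Omega$, with $|s|\to\infty$. Regarded as functions of $\sigma$, the elements of $\eH$ form a slow standard field.
\end{lemma}

\begin{proof}
Set $k=\sigma/(s\sigma')$. Since $\sigma/s$ increases, $0<k<1$ on the real axis. Let $c$ be the limit of $k$. Shrinking $\Omega=\Omega_\eta$, we may assume that Lemma \ref{lemma: est}(a) holds there for $k$. For large $\rho=\sigma(r)$, solve
\[
ds/d\theta=isk(s),\quad s(0)=r,\quad|\theta|<\pi/2.
\]
While $s$ stays in $\Omega$ we have $\sigma(s)=\rho e^{i\theta}$, $r/C\le|s|\le Cr$, and $|d\arg s/d\theta|\le k(|s|)+\eta(|s|)$. If $c<1$, then $s$ stays in a proper subsector of the half-plane. If $c=1$, then $r\ge\sqrt\rho$ and $|\arg s|\le|\theta|+2\eta(\sqrt\rho/C)$, so $s$ stays in $\Omega$ as long as $\cos\theta>3\eta(\sqrt\rho/C)$. In either case we get a continuous, hence holomorphic, inverse of $\sigma$ on a standard domain. It follows that the new field is standard. It is slow because $\sigma'\to\infty$.
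\end{proof}

\section{Frames and their asymptotic algebras}\label{s: 3}

Fix a nonprincipal ultrafilter on $\mathbb N$, and denote by $\sR$ the corresponding ultrapower of $\bR$. A point $q\in\sR^k$ is represented by a sequence. We say that $U\subset\bR^k$ \emph{contains} $q$ if it contains almost all terms of the sequence. If $\eU$ is a filter base, a statement holds \emph{along} $\eU$ if it holds on some $U\in\eU$. Limits and estimates along $\eU$ are understood accordingly.

\begin{definition}
A \emph{frame} centered at $q\in\sR^k$ consists of the following data.
\begin{enumerate}
\item[($F_1$)] A filter base $\eU$ of connected open subsets of $\bR^k$ containing $q$, a field $\bF\supset\bR$ of germs along $\eU$ of real analytic functions, and a positive analytic germ $x$ which tends to $0$ along $\eU$.
\item[($F_2$)] A family of germs at $+\infty$ of analytic curves $\gamma(s)$ in $\bR^k$, with $x\circ\gamma=e^{-s}$, each equipped with a standard Hardy field $\eH_\gamma$.
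\end{enumerate}
We write $\gamma\subset U$ if $\gamma(s)\in U$ for large $s$, and we impose two conditions.
\begin{enumerate}
\item[($F_3$)] Each $f\in\bF$ is \emph{defined over} some $U\in\eU$. This means that $f$ is analytic on $U$, and $f\circ\gamma\in\eH_\gamma$ for all $\gamma\subset U$.
\item[($F_4$)] An analytic function on $U\in\eU$ which vanishes on all $\gamma\subset U$ is zero.
\end{enumerate}
The frame is \emph{slow} if all $\eH_\gamma$ are slow and each $f\in\bF$ is $O(x^{-\delta})$ along $\eU$ for every $\delta>0$. It is \emph{full} if $\bF$ is real closed, $x\in\bF$, each $f\in\bF$ is $O(x^{-N})$ for some $N$, and logarithmic derivatives in each $\eH_\gamma$ are bounded.
\end{definition}

Since $\bF$ is a field, each $f\in\bF$ has along $\eU$ a constant sign, that of $f(q)$. We always take $U$ so small that $x<1$ on it.

Let $\gamma\subset U$. Suppose $f=f_1/f_2$, where $f_1,f_2\in\bF$ are defined over $U$ and $f_2\circ\gamma\ne0$. We call $(f_1\circ\gamma)/(f_2\circ\gamma)\in\eH_\gamma$ the \emph{trace} of $f$ on $\gamma$. Because $U$ is connected, an identity between germs analytic on $U$ holds throughout $U$. Thus the trace is well defined, and it is a ring homomorphism on the ring of elements that have one.

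For the rest of this section we fix a slow frame and a number $\kappa>0$.

\begin{definition}\label{def: W}
For $U\in\eU$ and $0<\ve<\kappa$, let $W_m(U,\ve)$ be the set of analytic functions $G$ on $\{(y,u)\in U\times\bC^m;\ |u|<x(y)^\ve\}$, holomorphic in $u$ and real for real $u$, which admit a series
\[
\hat G=\sum g_{\alpha,j}\,x^\alpha u^j,\qquad\alpha\in\bR,\ j\in\mathbb Z_{\ge0}^m,\ g_{\alpha,j}\in\bF,
\]
with the following properties. For every $N$ only finitely many terms have \emph{weight} $\alpha+\ve|j|\le N$. Denote their sum by $G_N$.
\begin{enumerate}
\item[($W_1$)] For every $N$ we have $G-G_N=O(x^N)$ along $\eU$, uniformly in $u$.
\item[($W_2$)] For every $\gamma\subset U$ there is a standard domain $\Omega$ such that all the $g_{\alpha,j}$ have traces which are slow on $\Omega$, the function $G(\gamma(s),u)$ extends holomorphically to $\{s\in\Omega,\ |u|<|e^{-\ve s}|\}$, and there $G-G_N=O(e^{-N\re s})$ for every $N$. Here $G_N$ is evaluated using the traces and $x=e^{-s}$.
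\end{enumerate}
We denote by $W_m$ the direct limit as $U$ shrinks and $\ve\nearrow\kappa$.
\end{definition}

Clearly $W_m$ is an algebra containing $\bF$, all the powers $x^\alpha$, the $u_i$ and $W_{m-1}$. It is stable under orthogonal changes of $u$. It is also stable under $\pa/\pa u_i$, with the same $U$ and any larger $\ve$.

\begin{lemma}\label{lemma: W}
(a) The series $\hat G$ is unique, and $\hat G=0$ implies $G=0$.

\noindent(b) $W_0$ is a field. Its nonzero elements have the form $gx^\alpha(1+O(x^\delta))$, with $g\in\bF\setminus0$ and $\delta>0$.

\noindent(c) Let $G\in W_m(U,\ve)$, $\gamma\subset U$, and $u\in(\eH_\gamma^e)^m$ with $|u(s)|<e^{-\kappa s}$ for large real $s$. Then $G(\gamma(s),u(s))\in\eH_\gamma^e$.

\noindent(d) Suppose $G$ is a function as in the first sentence of Definition \ref{def: W}, and $H_N\in W_m(U,\ve)$. Suppose $G-H_N=O(x^N)$ along $\eU$ and, for each $\gamma\subset U$, on one complex domain as in $(W_2)$ which serves for all the $H_N$ and to which $G$ extends. Then $G\in W_m(U,\ve)$.
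\end{lemma}

\begin{proof}
(a) Uniqueness follows from the Cauchy estimates in $u$, since $1/g=O(x^{-\delta})$ for every nonzero $g\in\bF$ and every $\delta>0$. If $\hat G=0$, all the traces vanish. Fix a real vector $v$ with $|v|<1$. By Lemma \ref{lemma: PL}, the function $G(y,x(y)^\ve v)$ vanishes on every $\gamma\subset U$. By $(F_4)$ it is zero.

(d) By uniqueness, $\hat H_N$ and $\hat H_{N'}$ agree in weights below $\min(N,N')$. Their limit is a series for $G$.

(b) Let $gx^\alpha$ be the leading term. Shrink $U$ so that $1/g$ is defined over it and the element has no zeros on it. Then use the geometric series, Lemma \ref{lemma: est}(b), and (d).

(c) On a standard domain $u=O(e^{-\kappa\re s})$. Substitute the series of $u$ in $(W_2)$.
\end{proof}

\begin{proposition}[Weierstrass division]\label{prop: wei}
Let $0\ne G\in W_m$, $m\ge1$. After an orthogonal change of $u$, there is a unit $Q\in W_m$ such that $QG$ is a monic polynomial in $W_{m-1}[u_m]$, and every $H\in W_m$ is congruent modulo $G$ to an element of $W_{m-1}[u_m]$.
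\end{proposition}

\begin{proof}
Among the pairs $(\alpha,|j|)$ occurring in $\hat G$, take those that minimize $\alpha+\kappa|j|$, and among them the pair $(\alpha_0,d)$ with the largest $|j|$. For all $\ve<\kappa$ close to $\kappa$, it is the unique minimizer of $\alpha+\ve|j|$. The corresponding terms form $x^{\alpha_0}$ times a homogeneous polynomial of degree $d$ over $\bF$. After an orthogonal change, the coefficient $g$ of $u_m^d$ in this polynomial is nonzero.

Given $H$, choose $\ve<\ve'<\kappa$ close enough to $\kappa$, and substitute $u_m=x^\ve v_m$ and $u_i=x^{\ve'}v_i$ for $i<m$. Then $G$ and $H$ become analytic functions of $y$ with values in the Banach algebra $A$ of bounded holomorphic functions on the unit polydisc, and
\[
\tilde G:=G/(gx^{\alpha_0+\ve d})=v_m^d-E,\qquad\|E\|=O(x^\delta),\quad\delta>0.
\]
This estimate holds along $\eU$. If $1/g$ is defined over $U$, it also holds on a standard domain of each $\gamma\subset U$.

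Let $\tau:A\to A$ be the bounded operator which takes the quotient in the division by $v_m^d$. Shrink $U$ so that $\|\tau\|\,\|E\|<1/2$ on it, and set
\[
\tilde Q=\sum_{i\ge0}(\tau\circ E)^i(\tau H).
\]
Then $\tau(H-\tilde Q\tilde G)=0$, so $H-\tilde Q\tilde G$ is a polynomial of degree $<d$ in $v_m$. The operator $\tau$ acts termwise on the expansions, so the partial sums have expansions whose coefficients are polynomials in $1/g$ and the coefficients of $\hat G,\hat H$. The $i$-th term gains a factor $O(x^{i\delta})$. By Lemma \ref{lemma: W}(d), $\tilde Q\in W_m$, and the coefficients of the remainder are in $W_{m-1}$. Finally, for $H=v_m^d$ we get $\tilde Q=1+O(x^\delta)$. This is a unit, and rescaling it gives $Q$.
\end{proof}

\section{Extension of frames}\label{s: 4}

Consider a slow frame centered at $q$. An element of $\sR$ is \emph{negligible} if its absolute value is less than $x(q)^N$ for every $N\in\mathbb N$. We now adjoin a small vector to the frame, up to a negligible error.

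\begin{proposition}\label{prop: ext}
Let $u^*\in\sR^m$ satisfy $|u^*|<\frac12x(q)^\kappa$. After an orthogonal change of $u$, there are an integer $d\le m$, a full frame $(\eU',\bF')$ in the variables $y'=(y,u_1,\dots,u_d)$, centered at $q'=(q,u_1^*,\dots,u_d^*)$ and with the same function $x$, and a vector $\vfi\in(\bF')^m$, with the following properties.

\noindent(a) $\vfi_i=u_i$ for $i\le d$, $|\vfi|<x^\kappa$ along $\eU'$, and $u^*-\vfi(q')$ is negligible.

\noindent(b) Each $U\in\eU$ contains the projection of some $U'\in\eU'$, and the new curves project to old curves.

\noindent(c) For each $(U,\ve)$ there is $U'\in\eU'$ such that, for all $G\in W_m(U,\ve)$, the germ $G(y,\vfi(y'))$ belongs to $\bF'$ and is defined over $U'$.
\end{proposition}

\begin{proof}
\step{1} \emph{Free and dependent variables.} Each value $G(q,u^*)$, $G\in W_m$, is bounded by a power of $1/x(q)$. So the $G$ with negligible value form an ideal $I$. By the Cauchy estimates, a negligible change of $u^*$ changes these values negligibly.

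If $I\ne0$, Proposition \ref{prop: wei} provides a monic $P_m\in I\cap W_{m-1}[u_m]$. Repeat with $I\cap W_{m-1}$, and so on. Since $I\cap W_0=0$ by Lemma \ref{lemma: W}(b), we reach $d$ with $I\cap W_d=0$. For $j>d$ we have monic polynomials $P_j\in I\cap W_{j-1}[u_j]$ such that each element of $W_j$ is congruent modulo $P_j$ to an element of $W_{j-1}[u_j]$.

\step{2} \emph{Connected cells.} Call a curve $(\gamma(s),u(s))$ in $\bR^k\times\bR^j$ \emph{admissible} if $\gamma$ belongs to the frame and $u\in(\eH_\gamma^e)^j$. We claim that, for $j\le d$ and nonzero $G\in W_j(U,\ve)$, there is a connected open set
\[
C\subset\bigl\{(y,u)\in U\times\bR^j;\ |u|<x^\kappa,\ G(y,u)\ne0\bigr\}
\]
which contains $(q,u_1^*,\dots,u_j^*)$ and satisfies $(F_4)$ for the admissible curves.

For $j=0$ take a smaller member of $\eU$. For $j>0$, rotate $(u_1,\dots,u_j)$, shrink $U$ and increase $\ve$, so that $G\cdot(x^{2\kappa}-\sum u_i^2)$ is a nowhere vanishing multiple of a monic polynomial $P$ in $u_j$ with coefficients in $W_{j-1}(U,\ve)$. Apply the inductive assumption to the first nonzero subdiscriminant of $P$, and let $C'$ be the resulting set.

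Over $C'$ the number of distinct complex roots of $P$ is constant. So its real roots are analytic functions on $C'$ whose graphs do not meet. Two of them describe the boundary of the ball $|u|<x^\kappa$. Since $I\cap W_j=0$, the number $u_j^*$ lies strictly between two consecutive roots $\rho_-<\rho_+$. Let $C$ be the band between their graphs.

For $0<\theta<1$, the function $(1-\theta)\rho_-+\theta\rho_+$ lifts admissible curves in $C'$ to admissible curves in $C$. This follows from Lemma \ref{lemma: W}(c), because $\eH_\gamma^e$ is real closed. An analytic function on $C$ vanishing on the admissible curves therefore vanishes on the graphs of all these functions, and so on $C$. This proves the claim.

\step{3} \emph{The new frame.} For $j=d$, take the connected component containing $C$ of the set displayed in Step 2. As $U$ and $G$ vary, these components form a filter base $\eU'$, since we can multiply the functions $G$. The new curves are the admissible ones, with Hardy fields $\eH^e_\gamma$. Step 2 gives $(F_4)$ and (b).

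The fractions of elements of $W_d$ form a field of germs along $\eU'$, which satisfies $(F_3)$ by Lemma \ref{lemma: W}(c). Let $\bF'$ consist of the analytic germs algebraic over it. The discriminant of an irreducible polynomial has no zeros on some $U'$, so its real roots are analytic there. Hence $\bF'$ is a real closed field. It satisfies $(F_3)$ because $\eH_\gamma^e$ is real closed.

Since $I\cap W_d=0$, each fraction is bounded at $q'$ by a power of $1/x$. The same then holds for all elements of $\bF'$, first at $q'$, and then along $\eU'$ because signs are constant. Thus the frame is full, and no nonzero element of $\bF'$ is negligible at $q'$.

\step{4} \emph{The dependent variables.} Let $j>d$. Suppose $\vfi_1,\dots,\vfi_{j-1}$ have been found, and substituting them maps $W_{j-1}$ into $\bF'$. Then $P_j$ becomes a monic polynomial over $\bF'$, whose value at $(q',u_j^*)$ is negligible. Hence so is the value of one of its irreducible factors. This factor cannot be $(u_j-a)^2+b^2$ with $b\ne0$. So it is $u_j-\vfi_j$ for some $\vfi_j\in\bF'$.

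The inequality $|(\vfi_1,\dots,\vfi_j)|<x^\kappa$ holds at $q'$, hence along $\eU'$. Division by $P_j$ shows that the substitution maps $W_j$ into $\bF'$. This proves (a) by induction on $j$. For (c), choose $U'$ projecting into $U$, such that $\vfi$ is defined over $U'$ and $|\vfi|<x^\kappa$ on it, and apply Lemma \ref{lemma: W}(c).
\end{proof}

\section{The finiteness theorem}\label{s: 5}

We now prove Theorem \ref{th: fin}. It suffices to show that \emph{every point $p$ represented by a sequence in $X$ is contained in a connected subset of $X$}. Indeed, this fails for a sequence whose terms lie in distinct components. We may assume $p$ is not represented by a constant sequence.

\step{1} \emph{Coordinates.} For each $i$ such that $t^i$ is infinite at $p$, consider the values at $p$ of $t^i$ and of the products $\lambda_j^i(a^i)t^i$. There are positive infinite numbers $L_1,\dots,L_r$, with $L_l/L_{l+1}$ infinitesimal, such that each of these values is a real linear combination of the $L_l$ plus a finite remainder. To find them, choose a value of largest modulus, subtract suitable real multiples of it from the others, and repeat. Set $L_0=1$.

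Form an infinitesimal vector $z^*\in\sR^n\setminus0$ by listing
\begin{itemize}
\item the ratios $z_l^*=L_{l-1}/L_l$, $1\le l\le r$;
\item the infinitesimal parts of the remainders and of the finite coordinates of $p$;
\item the reciprocals of the infinite coordinates of $p$ other than the $t^i$.
\end{itemize}
From now on $L_l$ denotes the function $1/(z_1\cdots z_l)$. We have $p=\pi(z^*)$, where each component of $\pi$ has the form $c+z_j$, $1/z_j$, or $\sum c_lL_l+c+z_j$.

The \emph{level} of $F_i$ is the largest $l$ such that $L_l$ occurs in $t^i$. It is $0$ if $t^i$ is finite. If the level is $\ell>0$, then at $z^*$ we have relations
\begin{equation}\label{eq: rel}
\lambda_j^i(a^i)\,t^i=\sum_{1\le l\le\ell}c_lL_l+c+z_{j'}.
\end{equation}
Multiplied by $z_1\cdots z_\ell$, they become analytic equations near $z=0$.

Fix a closed polydisc about $0\in\bC^n$, so small that the $a^i$ map it into their polydiscs and the $F_i$ of level $0$ are holomorphic near it. Let $\eB_0$ be the algebra of real holomorphic functions defined near this polydisc. Let $\eB_\ell$ be generated by $\eB_{\ell-1}$, $L_\ell$, all $e^{cL_\ell}$ with $c\in\bR$, and the $F_i\circ\pi$ of level $\ell$. Finally, set $w_\ell=z_1\cdots z_{\ell+1}$ for $\ell<r$, and $w_r=0$.

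\step{2} \emph{Stages.} A \emph{stage of type $(\ell,m)$} consists of a slow frame centered at some $q$, a number $\kappa>0$, a map $z(y)$ with components in $W_0$, a linear injection $J:\bR^m\to\bR^n$ and a vector $u^*\in\sR^m$, with the following properties.
\begin{enumerate}
\item[($S_1$)] $z^*=z(q)+Ju^*$ and $|u^*|<\frac12x(q)^\kappa$.
\item[($S_2$)] The functions $z(y)$ and $w_\ell(z(y))\log x$ tend to $0$ along $\eU$, and along all the curves in some $U$.
\item[($S_3$)] There is one pair $(U,\ve)$ such that $b(z(y)+Ju)\in W_m(U,\ve)$ for all $b\in\eB_\ell$.
\end{enumerate}
Here is a stage of type $(0,n-1)$. Let $\pm z_j^*=q>0$ be a coordinate of $z^*$ of largest modulus. Take the intervals $0<x<1/N$, the field $\bF=\bR$, and the single curve $x=e^{-s}$, with the field of convergent Puiseux series. Let $z(x)=\pm xe_j$ and $\kappa=1/2$, and let $u$ consist of the other coordinates. Property $(S_3)$ is Taylor's formula.

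Given a stage, apply Proposition \ref{prop: ext}. Set $z'(y')=z(y)+J\vfi(y')$, and let $J'$ be the restriction of $J$ to the last $m'=m-d$ coordinates. Then
\[
z^*=z'(q')+J'v^*,\qquad v^*\in\sR^{m'}\ \text{negligible}.
\]
Since $|\vfi|<x^\kappa$, the map $z'$ satisfies $(S_2)$. Apply Proposition \ref{prop: ext}(c) to the functions in $(S_3)$ and their $u$-derivatives. We obtain one $U'\in\eU'$ with the following property.
\begin{enumerate}
\item[($T$)] For every $b\in\eB_\ell$, the function $b(z'(y')+J'v)$ is holomorphic for $|v|<|x|^\kappa$ and bounded by a power of $1/|x|$, both along $\eU'$ and on a standard domain of each curve in $U'$. It is analytic over $U'$, and its Taylor coefficients in $v$ belong to $\bF'$ and are defined over $U'$.
\end{enumerate}

Suppose $\ell=r$ and $v^*=0$. Then $p=\pi(z'(q'))$. The coordinates of $\pi\circ z'$ and the functions $F_i\circ\pi\circ z'$ belong to $\bF'$. So the functions defining $X$ and the cylinders have constant signs on some $U'$. Thus $\pi(z'(U'))$ is a connected subset of $X$ containing $p$, and we are done.

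In every other case we construct a stage of type $(\ell+1,m')$ or $(\ell,m'-1)$. This cannot go on forever, so the theorem will follow.

Write $w=w_\ell\circ z'\in\bF'$. If $w\ne0$, its factors are not negligible at $q'$, and differ negligibly from the positive numbers $z_l^*$. So $w>0$. We distinguish two cases.

\smallskip
\noindent\emph{Case I.} $w\ne0$ and $|v^*|<\frac12e^{-\tilde\kappa/w(q')}$ for some real $\tilde\kappa>0$. This includes the case $v^*=0$, $\ell<r$.

\noindent\emph{Case II.} All the remaining cases. Then $v^*\ne0$ and $w(q')\log|v^*|$ is infinitesimal.

\step{3} \emph{Case II: a new free variable.} After a signed permutation of the coordinates, $v_1^*>0$ is a coordinate of largest modulus. Introduce a new variable $\tilde x$. We use the center $(q',v_1^*)$, the field $\bF'$, and the sets
\[
\tilde U=\bigl\{(y',\tilde x);\ y'\in U',\ \ N\log(1/x)<\log(1/\tilde x),\ \ Nw\log(1/\tilde x)<1\bigr\}.
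\]
Here $N\in\mathbb N$, and $U'$ is so small that $0\le N^2w\log(1/x)<1$ on it, which is possible by $(S_2)$. These sets are connected, contain the center, and form a filter base.

Put $\psi=(\log(1/x)/w)^{1/2}$ if $w\ne0$, and $\psi=(\log x)^2$ if $w=0$. Then $\psi/\log(1/x)\to\infty$ and $w\psi\to0$, along $\eU'$ and along the curves in some fixed $U_0'$ over which $w$ is defined. Lift each of these curves to the graphs $\tilde x=e^{-c\psi}$, $1\le c\le2$, and parametrize the lifts by $\sigma=c\psi$. We have $\sigma\in\eH_\gamma$, because this field is real closed. By Lemma \ref{lemma: par}, the reparametrized Hardy fields are slow and standard.

Over a small enough member of $\eU'$, all these graphs lie in a given $\tilde U$. An analytic function on $\tilde U$ vanishing on the lifted curves vanishes on these graphs, hence on an open set. This proves $(F_4)$. The frame is slow, since $1/x=O(\tilde x^{-\delta})$ for all $\delta>0$.

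Take $\tilde z=z'+\tilde xJ'e_1$, $\kappa=1/2$, and $u=(v_2,\dots,v_{m'})$. Properties $(S_1)$ and $(S_2)$ are immediate. On each new curve $1/x$ is slow on a standard domain, by Lemma \ref{lemma: est}(b). Therefore $(T)$, Lemma \ref{lemma: par} and the Cauchy estimates show that the Taylor series in $(\tilde x,u)$ satisfy $(W_1)$ and $(W_2)$, with a pair $(\tilde U,\ve)$ independent of $b$. This is $(S_3)$.

\step{4} \emph{Case I: a new exponential.} Keep $\eU',\bF',z',J'$, and take $\tilde x=e^{-1/w}$, $\tilde\kappa$ and $v^*$. Keep the curves in a small $U_0'$, and parametrize them by $\sigma=1/w$. By $(S_2)$ and Lemma \ref{lemma: par} we obtain a slow frame. Property $(S_1)$ holds by assumption. Property $(S_2)$ holds for the index $\ell+1$, because $w_{\ell+1}\log(1/\tilde x)$ equals $z_{\ell+2}$ or $0$. As in Step 3, $(T)$ gives $(S_3)$ for $\eB_\ell$. It remains to treat the new generators of $\eB_{\ell+1}$.

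We drop the primes and tildes, and write $L=L_{\ell+1}(z(y))$. Thus $x=e^{-L}$, and $L=s$ on the curves. Fix $0<\ve<\kappa$ and a small $U$, such that $L$ and all the germs $b(z(y))$, $b\in\eB_\ell$, are defined over $U$, and $z\to0$ on the curves in $U$.

The relations \eqref{eq: rel} of level $\ell+1$ hold identically for $z=z(y)$. Indeed, after clearing denominators they give elements of $\bF$ whose values at the center were negligible in the full frame, and such elements are zero.

Let $(a,t)$ be the arguments of some $F_i$ of level $\ell+1$, evaluated at $z(y)+Ju$. We also allow $t=L_{\ell+1}$ with no parameter $a$, which accounts for the generators $L_{\ell+1}$ and $e^{cL_{\ell+1}}$. Let $a_0$ be the value of $a$ at $z=0$.

We first show that every exponential polynomial $h(a,t)$ lies in $W_m(U,\ve)$. By \eqref{eq: rec}, near $a_0$ it is a finite sum of terms
\begin{equation}\label{eq: term}
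\frac{c(a)}{d(a)}\,t^je^{\mu(a)t}\,\Theta_j\bigl(\nu_1(a)t,\dots,\nu_j(a)t\bigr).
\end{equation}
Here $c$ is holomorphic on $P$, $d$ is a product of elements of $\Lambda$ with $d(a_0)\ne0$, $\mu,\nu_i\in\Lambda$, and $\nu_i(a_0)=0$. By \eqref{eq: rel}, at $u=0$ we have
\[
\mu(a)t=-\alpha L+\bigl(\text{a linear combination of }1,\ z_1,\dots,z_n,\ L_1,\dots,L_\ell\bigr).
\]
The same holds for $\nu_i(a)t$ with $\alpha=0$, since $\nu_i(a)t/L\to0$. Thus, at $u=0$, the functions $x^{-\alpha}e^{\mu t}$ and $e^{\nu_it}$ are of the form $b(z(y))$ with $b\in\eB_\ell$. Apply \eqref{eq: theta} both in $\bF$ and in each $\eH_\gamma$. It shows that the germs $\pa^\beta\Theta_j(\nu t)$ belong to $\bF$ and are defined over $U$.

Multiply \eqref{eq: term} by $x^{-\alpha}$. Its Taylor coefficients in $u$ are polynomials in the germs just listed, in $L$, in germs $b(z(y))$ with $b\in\eB_0$, and in $1/d(a)$. So they belong to $\bF$, and they have traces on all $\gamma\subset U$, since $d(a)\to d(a_0)\ne0$ on $\gamma$.

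On the ball $|u|<|L|^{-3}$ the quantities $a$, $t$, $\mu t$, $\nu_it$ vary by $o(1)$, because $|z_l|\ge1/|L|$ for $l\le\ell+1$. So our product is holomorphic on this ball, and bounded there by
\[
C|L|^j\exp\Bigl(C\sum_{1\le l\le\ell}|\re L_l|\Bigr).
\]
This bound is $O(x^{-\delta})$ along $\eU$ for all $\delta>0$. By Lemma \ref{lemma: est}(b), applied to $e^{\pm L_l}$, it is also $O(e^{\delta\re s})$ on a standard domain of $\gamma$ which does not depend on $h$. The Cauchy estimates now give $(W_1)$ and $(W_2)$. Hence $h\in W_m(U,\ve)$, with a domain in $(W_2)$ independent of $h$.

Finally, consider $F_i$ itself, for $|u|<|x|^\ve$. Let $c>0$ be the coefficient of $L_{\ell+1}$ in $t$. If $U$ is small, then $(a,t)\in D$ over $U$, and $\re t\sim cL$ along $\eU$. On a curve $\gamma\subset U$ we have $t=sk(s)+o(1)$, where $k\in\eH_\gamma$ and $k\to c$. By Lemma \ref{lemma: est}(a), $\im k$ and $\im\lambda_j(a)$ are $O(\eta(|s|))$ for some gauge $\eta$. On $\Omega_{\tilde\eta}$, where $\tilde\eta/\eta\to\infty$, we obtain
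\[
\re t\sim c\re s,\qquad\im t=o\bigl((\re t)^2\bigr),\qquad\im\lambda_j(a)\,\im t=o(\re t).
\]
Thus $(a,t)\in D$ there as well, and $F_i-p_N=O(|x|^{cN/2})$ in both settings. By Lemma \ref{lemma: W}(d), $F_i\in W_m(U,\ve)$. This proves $(S_3)$, and completes the proofs of Theorem \ref{th: fin} and Theorem C. \qed

\section{Flows near a normally hyperbolic zero}\label{s: 6}

We do not use normal forms. We only need to follow trajectories that start exponentially close to a stable manifold.

\begin{proposition}\label{prop: dulac}
Consider a real analytic system on a neighborhood of $0\in\bR^m$,
\[
\dot X=A(a)X+g(X,a),\qquad g=O(|X|^2),
\]
with flow $\Phi^a$. Suppose $A(a)$ is upper triangular, with diagonal entries $\lambda_j(a)$. Suppose the span $E$ of the first $k$ basis vectors is invariant, and $\lambda_1(a_0),\dots,\lambda_k(a_0)<0$. Then there is $K>0$ such that
\[
\Phi_t^a(X_0+e^{-Kt}b),\qquad X_0\in E,
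\]
has Dulac components, for $(a,X_0)$ near $(a_0,0)$ and $|b_j|<2$.
\end{proposition}

\begin{proof}
Choose $\omega>0$ with $\lambda_j(a_0)\le-4\omega$ for $j\le k$, and set $K_0=1+\max|\lambda_j(a_0)|$. Fix $0<\ve<1/4$ with $8m\ve\le\omega/2$, and a polydisc on which $|\lambda_j(a)-\lambda_j(a_0)|\le\ve$. Write $\tau=\re t$. We work on the set
\[
D^+=\bigl\{\tau>0,\ |\im t|<\tau^2,\ |\im\lambda_j(a)\,\im t|<\ve\tau\ \ \forall j\bigr\}.
\]

\step{1} \emph{Complex time.} Join $0$ to $t$ by the parabola
\[
t(\theta)=\theta+i(\theta/\tau)^2\im t,\qquad0\le\theta\le\tau.
\]
It stays in $D^+$, $|t'(\theta)|\le1+2\theta$, and $\re(\lambda_jt'(\theta))$ is within $3\ve$ of $\lambda_j(a_0)$. Since $A$ is triangular, for $\theta'\le\theta$ we have
\[
\|e^{(t(\theta)-t(\theta'))A}\|\le C(1+\theta')^me^{K_0(\theta-\theta')}.
\]
On $E$ the same holds with $-3\omega$ in place of $K_0$.

Let $V_0$ be the solution starting at $X_0\in E$. As long as $|V_0|\le\delta e^{-\omega\theta}$, Duhamel's formula gives $|V_0|\le C(|X_0|+\delta^2)e^{-\omega\theta}$. So for small $\delta$, and smaller $X_0$, this bound persists along the whole parabola.

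Let $V_0+Y$ be the solution starting at $X_0+Y_0$. As long as $|Y|\le\delta e^{-\omega\theta}$, the nonlinear term in the equation for $Y$ is at most $Ce^{-\omega\theta}|Y|$. Gronwall's inequality then gives $|Y|\le C|Y_0|e^{K_0\theta}$. Set $K=K_0+\omega+1$. We deduce that, for a small $c>0$, the function $\Phi_t^a(X_0+Y_0)$ is holomorphic and bounded for $(a,t)\in D^+$ and $|Y_0|<ce^{-(K-1)\tau}$. Writing its Taylor series as $\sum V_jY_0^j$, we get $V_j=O(e^{(K-1)|j|\tau})$ and, for large $\tau$,
\begin{equation}\label{eq: taylor}
\Phi_t^a(X_0+e^{-Kt}b)=\sum_{|j|<N}V_j\,e^{-K|j|t}b^j+O(e^{-N\tau}).
\end{equation}

\step{2} \emph{Linear equations.} Let $\eQ_N$ be the set of holomorphic functions on $D^+$ which differ from an exponential polynomial by $O(e^{-N\tau})$, and let $\eQ=\bigcap_N\eQ_N$. Exponential polynomials are $O(e^{C\tau})$ on $D^+$, so $\eQ$ is an algebra. We claim that, for solutions with bounded holomorphic initial values,
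\begin{equation}\label{eq: boot}
\dot V=AV+h,\quad h\in\eQ_N\quad\Longrightarrow\quad V\in\eQ_{N-\omega/2}.
\end{equation}
By triangularity it suffices to treat $\dot V=\lambda V+h$, $\lambda=\lambda_j$, with a loss of $8\ve$. The exponential polynomial part of $h$ contributes an exponential polynomial, so assume $h=O(e^{-N\tau})$.

If $N>-\lambda(a_0)+4\ve$, then $-\int_0^\infty e^{-\lambda\theta}h(t+\theta)\,d\theta$ is a solution of size $O(e^{-N\tau})$. It differs from $V$ by $e^{\lambda t}$ times a bounded holomorphic function of the parameters. Otherwise, integration from $0$ along the parabola gives a solution of size $O(e^{-(N-8\ve)\tau})$. This proves \eqref{eq: boot}.

\step{3} \emph{Bootstrap.} We have $V_0=O(e^{-\omega\tau})$. Suppose $V_0=p+O(e^{-N\tau})$, with $N\ge\omega$ and $p$ an exponential polynomial. Then $p=O(e^{-\omega\tau})$. Replacing $g$ by a long Taylor polynomial, and using $g=O(|X|^2)$, we find $g(V_0,a)\in\eQ_{N+\omega}$. By \eqref{eq: boot}, $V_0\in\eQ_{N+\omega/2}$. Hence $V_0\in\eQ$, and all the derivatives of $g$, evaluated at $V_0$, lie in $\eQ$.

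For $|j|>0$ we have
\[
\dot V_j=AV_j+D_Xg(V_0,a)V_j+h_j,
\]
where $h_j$ is a polynomial in the earlier coefficients and in derivatives of $g$ at $V_0$. By induction $h_j\in\eQ$. The matrix $D_Xg(V_0,a)$ lies in $\eQ$ and is $O(e^{-\omega\tau})$. So $V_j\in\eQ_N$ implies $V_j\in\eQ_{N+\omega/2}$. By Step 1, $V_j\in\eQ_N$ for some negative $N$. Hence $V_j\in\eQ$, and \eqref{eq: taylor} finishes the proof.
\end{proof}

We say that a normally hyperbolic zero $p$ is of \emph{real type} if $D\xi$ has only real eigenvalues at all the zeros near $p$. From now on, ``definable'' refers to $\SD$.

\begin{proposition}\label{prop: local}
Suppose $p$ is a zero of real type. Then there are a neighborhood $B$ of $p$ and a definable subset of the graph of $\Phi$ which contains $(t,X,\Phi_tX)$ whenever $t\ge0$ and $\Phi_{[0,t]}X\subset B$.
\end{proposition}

\begin{proof}
We use the classical stable manifold theorem with analytic parameters: the local stable manifolds of the zeros near $p$ are analytic, and depend analytically on the zero. Thus there are analytic coordinates $(x,v,y)$ in which $Z=\{x=y=0\}$ and the stable manifolds are $\{y=0,\ v=\mathrm{const}\}$. Then $\dot y=R(x,v,y)y$, where the eigenvalues of $R(p)$ are positive. So in a suitable norm, and near $p$, we have $\frac{d}{dt}|y|\ge\beta|y|$ for some $\beta>0$.

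At a zero $(0,v_0,0)$ the linearization is block upper triangular, with real eigenvalues. A block diagonal orthogonal matrix $O$ turns it into an upper triangular matrix $A$. Treat $v_0$, the entries of $A$ and the entries of the blocks of $O$ as \emph{independent} parameters $a$, and let $g$ be the nonlinear part of $\xi$ at $(0,v_0,0)$, conjugated by $O$. We obtain a family as in Proposition \ref{prop: dulac}, with $E$ the $x$-space.

The parameters which actually represent $\xi$, for $v_0$ in a small closed ball, form a compact subanalytic set. Cover it by finitely many of the neighborhoods given by that proposition. We deduce that there are $K,T_0>0$ and a small ball $B$ about $p$ such that
\[
G_+=\bigl\{(t,X,\Phi_tX);\ X\in B,\ t\ge T_0,\ |y(X)|\le e^{-Kt}\bigr\}
\]
is definable.

Suppose $\Phi_{[0,t]}X\subset B$. We may assume $|y|\le1$ on $B$, so $|y|\le e^{-\beta t/2}$ on the first half of this arc. Fix an integer $n\ge K/\beta$, and cut this half into $n$ arcs of duration $t/2n$. If $t\ge2nT_0$, each of them belongs to $G_+$. Applying the same argument to $-\xi$, and shrinking $B$, we also cut the second half into a fixed number of arcs from a definable subset of the graph. For bounded $t$ the flow is a restricted analytic map, hence definable. Composing these finitely many definable relations gives the required set.
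\end{proof}

\section{Tame Morse--Bott flows}\label{s: 7}

\begin{theorem}\label{th: arcs}
Let $\xi$ be a real analytic vector field on a real analytic manifold $M$, and let $K\subset M$ be a compact set in which all the zeros of $\xi$ are of real type. For every $L>0$ there is a definable subset of the graph of $\Phi$ which contains $(t,X,\Phi_tX)$ whenever the arc $\Phi_{[0,t]}X$ lies in $K$ and has length at most $L$.
\end{theorem}

\begin{proof}
Every point of $K$ has a neighborhood as in Proposition \ref{prop: local}. At a point where $\xi\ne0$ this is clear, since arcs in a small flow box have bounded duration. Choose a finite subcover, with Lebesgue number $\rho$. An arc of length at most $L$ is a concatenation of at most $1+2L/\rho$ arcs, each contained in one member of the cover. Compose the corresponding definable relations.
\end{proof}

\begin{proof}[Proof of Theorem B]
Theorem \ref{th: arcs} gives (c) $\Rightarrow$ (b), since negative times are obtained by exchanging the endpoints. Theorem C gives (b) $\Rightarrow$ (a).

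Assume (a). There are no periodic orbits, since their return times would form an infinite discrete definable set. The orbits form a definable family of curves in a compact set, so their lengths are uniformly bounded by the Crofton formula, as in \cite[\S 3]{N}. At a zero $p$ the map $t\mapsto D\Phi_t(p)=e^{tD\xi(p)}$ is definable. Suppose $D\xi(p)$ has an eigenvalue $\alpha+i\beta$ with $\beta\ne0$, and take $v\ne0$ in a corresponding invariant real plane. Then $e^{tD\xi(p)}v$ is parallel to $v$ exactly when $\beta t\in\pi\mathbb Z$. This contradicts $o$-minimality.
\end{proof}

\begin{proof}[Proof of Theorem A]
At a critical point, the linearization of $-\nabla^gf$ is self-adjoint. So the Morse--Bott condition says that all the zeros are of real type. Let $\Delta_f$ be the finite set of critical values. The same condition gives $|\nabla f|^2\ge c\dist(f,\Delta_f)$ on $M$, for some $c>0$. Using $f$ as a parameter, we see that every orbit has length at most
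\[
\int_{\min f}^{\max f}\frac{dr}{\sqrt{c\dist(r,\Delta_f)}}<\infty.
\]
Theorem B applies.

For a family, regard the gradients as one vector field on the product of $M$ with the parameter manifold. Near $M\times B$ its zero set is locally a graph over the parameters, so its zeros are of real type. By compactness, the constant $c$ and the number of critical values are controlled uniformly in $b\in B$. Apply Theorem \ref{th: arcs} to $K=M\times B$.
\end{proof}

The general properties of $o$-minimal structures \cite{Dr} now give the following consequence, in which no Smale condition is assumed.

\begin{corollary}
For every gradient flow as in Theorem A, the limit maps $\Phi_{\pm\infty}$ are definable. The stable and unstable manifolds of the critical components have finite volume, and $M$ has a triangulation compatible with all of them. The set
\[
\bigl\{\bigl(t/\sqrt{1+t^2},\,X,\,\Phi_tX\bigr);\ t\in\bR,\ X\in M\bigr\}
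\]
has finite $(\dim M+1)$-dimensional volume.
\end{corollary}

\begin{corollary}\label{cor: saddle}
Consider a real analytic family of planar vector fields near a hyperbolic saddle, resonant or not. The transition map between small analytic transversals to the separatrices is $\SD$-definable, jointly in the point and the parameter.
\end{corollary}

\begin{proof}
Adjoin the parameters as constant coordinates. The saddles form a manifold of zeros of real type. By Proposition \ref{prop: local}, the flow restricted to the arcs contained in a small ball is definable, and hence so is the first point where such an arc meets a transversal. Moving the transversals along the separatrices composes this map with restricted analytic maps.
\end{proof}

\end{document}
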